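\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\title[Danzer Sets and Dense Forests]{On Danzer Sets and Dense Forests below the Logarithmic Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\cA}{{\mathcal{A}}}
\newcommand{\cB}{{\mathcal{B}}}
\newcommand{\cF}{{\mathcal{F}}}
\newcommand{\cL}{{\mathcal{L}}}
\newcommand{\cP}{{\mathcal{P}}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\df}{{\, \stackrel{\mathrm{def}}{=}\, }}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|{#1}\right\|}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem{remark}[thm]{Remark}
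\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
This paper concerns discrete sets $Y\subseteq\R^2$ that meet every convex set of area one. Danzer asked in 1965 whether such a set can have $O(r^2)$ points in the disk of radius $r$, and in 1971 Bambah and Woods achieved $O(r^2\log r)$. We show that $O(r^2\log^{0.92}r)$ points suffice. We also obtain a planar forest of finite density in which every line segment of length $C\eps^{-1}\log^{0.92}(1/\eps)$ passes within $\eps$ of a tree. The obstacles are central projections of commensurable lattices in $\R^3$, arranged so that an empty convex set would force the existence of an impossibly short lattice vector.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Throughout, $\norm{x}$ is the Euclidean norm, $B(x,r)$ is the open ball of radius $r$ around $x$, and $\#S$ is the cardinality of $S$. The \emph{growth rate} of a discrete set $Y\subseteq\R^d$ is
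\[
G_Y(r)=\#\big(Y\cap B({\bf 0},r)\big),
\]
and $Y$ has \emph{finite density} if $G_Y(r)=O(r^d)$ as $r\to\infty$.

\begin{definition}\label{def:main}
Let $Y\subseteq\R^d$.
\begin{itemize}
\item $Y$ is a \emph{Danzer set} if it meets every convex set of volume $1$.
\item $Y$ is a \emph{dense forest} with \emph{visibility function} $T(\eps)$ if, for every $\eps\in(0,1/2]$, every line segment of length $T(\eps)$ is at distance less than $\eps$ from $Y$.
\item A finite set $Y\subseteq[0,1]^d$ is an \emph{$\eps$-net} if it meets every convex subset of $[0,1]^d$ of volume at least $\eps$.
\end{itemize}
\end{definition}

Boshernitzan and Solomon \cite{BS} studied how the growth rate of a set of obstacles is related to its ability to block lines of sight. The central quantitative question of this kind is Danzer's problem: is there a Danzer set of finite density? In the plane this is equivalent to asking for a dense forest of finite density with $T(\eps)=O(\eps^{-1})$, and to asking for $\eps$-nets of size $O(\eps^{-1})$. See \cite{SW} and the survey \cite{Adiceam}.

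Bambah and Woods \cite{BW} constructed a planar Danzer set with $G_Y(r)=O(r^2\log r)$. Solomon and Weiss \cite{SW} obtained $O(r^d\log r)$ in every dimension, using the random $\eps$-nets of size $O(\eps^{-1}\log(1/\eps))$ of Haussler and Welzl \cite{HW}. Dense forests originate in the work of Bishop \cite{Bishop}. After constructions by Alon \cite{Alon} and Tsokanos \cite{Tsokanos}, among others, Kashkan \cite{Kashkan} reached $T(\eps)=O(\eps^{-(d-1)}\log(1/\eps))$ with finite density. Thus the same logarithm appears in explicit constructions, which pay once for every dyadic scale, and in random ones, which pay for a union bound. In neighboring problems it is known to be necessary. This is the case for slightly bent rectangles (Pach and Tardos \cite{PT}), and for lines when area is replaced by the counting measure of an arbitrary finite set (Hoshen and Samotij \cite{HS}).

We prove that for planar convex sets a power of the logarithm can be saved.

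\begin{thm}\label{thm:Danzer}
There exists a Danzer set $Y\subseteq\R^2$ with
\[
G_Y(r)=O\big(r^2\log^{0.92}r\big).
\]
\end{thm}

If we insist on finite density, the same saving appears in the visibility.

\begin{thm}\label{thm:forest}
There exist a set $Y\subseteq\R^2$ of finite density and a constant $C$ such that $Y$ meets every bounded convex set $K$ with
\[
\area(K)\ge C\log^{0.92}(2+\diam K).
\]
In particular, $Y$ is a dense forest with $T(\eps)=O\big(\eps^{-1}\log^{0.92}(1/\eps)\big)$.
\end{thm}

Both theorems come from the following finite statement.

\begin{thm}\label{thm:net}
There are constants $\beta\in(0,0.92)$ and $C$ such that, for every $\eps\in(0,1/2]$, the unit square has an $\eps$-net with at most $C\eps^{-1}\log^{\beta}(1/\eps)$ points.
\end{thm}

\begin{remark}
These results do not settle Danzer's problem, and they apply only in the plane. We do not claim that the exponent is optimal.
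\end{remark}

\begin{remark}
Our building blocks are variants of the two-dimensional Farey set $\{(a/q,b/q)\mid q\le Q\}$. The translation between small sets that avoid Farey points and lattices in $\R^3$ is well known. See Marklof \cite{Marklof}, and Heersink \cite{Heersink} for finite covers of the space of lattices. The plan of repairing the holes of a first set by a sparser second set is used in \cite{Kashkan}, and Lemma \ref{lem:base} is a union bound in the manner of \cite{HW}. The saving comes from Lemmas \ref{lem:repair}--\ref{lem:scheme}.
\end{remark}

\subsection*{The structure of the paper}
Sections \ref{sec:Danzer} and \ref{sec:forest} contain the short derivations of Theorems \ref{thm:Danzer} and \ref{thm:forest} from Theorem \ref{thm:net}. The main work is the proof of Theorem \ref{thm:net} in Section \ref{sec:net}. Section \ref{sec:open} lists some questions.

\section{Proof of Theorem \ref{thm:Danzer}}\label{sec:Danzer}

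The passage from nets to Danzer sets is due to Solomon and Weiss \cite{SW}. We include an argument for completeness.

For $j\ge0$ let $Q_j=[-2^j,2^j]^2$. By Theorem \ref{thm:net} and rescaling, for $j\ge1$ there is a set $Y_j\subseteq Q_j$ of $O(4^jj^\beta)$ points that meets every convex subset of $Q_j$ of area at least $1/64$. Set
\[
Y\df Y_1\cup\bigcup_{j\ge2}(Y_j\setminus Q_{j-2}).
\]
For $r\ge2$, only the indices with $2^{j-2}<r$ contribute to $G_Y(r)$. Hence $G_Y(r)=O(r^2\log^\beta r)$.

Let $K$ be a convex set of area $1$. It is bounded, so there is a least $j\ge1$ with $K\subseteq Q_j$. If $j=1$ then $K$ meets $Y_1$. Otherwise pick $x\in K\setminus Q_{j-1}$. The set $x+\frac18(K-x)\subseteq K$ has area $1/64$. Its points are within $2^{j-2}$ of $x$ in the maximum norm, so it is disjoint from $Q_{j-2}$. It therefore contains a point of $Y_j\setminus Q_{j-2}$. \qed

\section{Proof of Theorem \ref{thm:forest}}\label{sec:forest}

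For $j\ge1$ set $r_j=2^{2^j}$ and $A_j=2^{0.92j}$. Tile the plane by closed squares of side $r_j$, and put the same rescaled $(A_j/r_j^2)$-net in every tile. By Theorem \ref{thm:net} we obtain a periodic set $Y_j$ of density
\[
\rho_j=O\big(A_j^{-1}\log^\beta r_j\big)=O\big(2^{-(0.92-\beta)j}\big),
\]
which meets every convex subset of a tile of area at least $A_j$.

We claim that some $x\in[0,r_j]^2$ satisfies
\begin{equation}\label{eq:maximal}
\#\big(Y_j\cap B(x,r)\big)\le C_1\rho_jr^2\qquad\text{for all }r>0,
\end{equation}
where $C_1$ is an absolute constant. For $r\ge r_j$ this holds for every $x$, by periodicity. For $r<r_j$, apply the Hardy--Littlewood maximal inequality to the counting measure of $Y_j\cap(-r_j,2r_j)^2$, whose mass is at most $9\rho_jr_j^2$. It shows that \eqref{eq:maximal} fails only on a subset of $[0,r_j]^2$ of area $O(r_j^2/C_1)$, which proves the claim.

Translate $Y_j$ and its tiling so that $x={\bf0}$, and set $Y\df\bigcup_jY_j$. Since $\sum_j\rho_j<\infty$, the set $Y$ has finite density.

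Given a bounded convex set $K$, let $j\ge1$ be minimal with $\diam K\le r_j$. Then $2^j=O(\log(2+\diam K))$, so the hypothesis gives $\area(K)\ge4A_j$ if $C$ is large. Four tiles of the $j$-th tiling cover $K$, and one of them meets $K$ in a convex set of area at least $A_j$. Hence $K\cap Y_j\ne\varnothing$.

For the last assertion, apply this to the rectangle of width $\eps$ centered on a segment of length $C_2\eps^{-1}\log^{0.92}(1/\eps)$, with $C_2$ large. \qed

\section{Proof of Theorem \ref{thm:net}}\label{sec:net}

In this section $n$ is a sufficiently large integer and $N=2^n$. Logarithms are natural, and all implied constants are absolute.

\subsection{Proof outline}
It is enough to pierce a family of at most $N^3$ parallelograms of area $4/N$. Each parallelogram $P$ determines a matrix $g_P\in\SL_3(\R)$. From a lattice $\Lambda\subseteq\R^3$ we produce two planar sets. The first has $O(N\log n)$ points and meets $P$ unless $g_P\Lambda$ has a short vector (Lemma \ref{lem:base}). The second has far fewer than $N$ points, and meets $P$ whenever the successive minima of $g_P\Lambda$ have a small product $\lambda_1\lambda_2^2$ (Lemma \ref{lem:repair}).

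We take the union of these sets over many sublattices of a single lattice. If $P$ is missed, then the sets of the first kind provide many short vectors, and the sets of the second kind force these vectors to be parallel. Congruence conditions then show that they are large multiples of a much shorter vector. Lemmas \ref{lem:merge}--\ref{lem:scheme} arrange that $O(n^\gamma)$ sets of the first kind, with $\gamma<0.92$, produce a vector of length at most $e^{-5n}$. For a typical lattice there is no such vector.

\subsection{Terminology}
A lattice in $\R^3$ is \emph{unimodular} if it has covolume $1$. Its first two successive minima are denoted by $\lambda_1\le\lambda_2$. A \emph{random lattice} is a unimodular lattice distributed according to the unique $\SL_3(\R)$-invariant probability measure. If $\Lambda$ is a random lattice, then so are its dual and its image under a fixed element of $\SL_3(\R)$. We use three classical facts.
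\begin{itemize}
\item (Siegel \cite{Siegel}) The expected number of non-zero points of a random lattice in a Borel set equals the volume of that set.
\item (Hermite, see \cite{Cassels}) Every unimodular lattice in $\R^3$ has a basis with $\norm{b_1}\norm{b_2}\norm{b_3}\le C_0$, where $C_0$ is an absolute constant.
\item (John \cite{John}) Every planar convex body contains an ellipse with at least a quarter of its area.
\end{itemize}

Let $\cP$ be the family of all parallelograms
\[
P=\big\{(x,y)\;\big|\;|x-x_0|\le L,\ |y-y_0-a(x-x_0)|\le W\big\}
\]
that are contained in $[0,1]^2$ and satisfy
\[
L\in\{2^{-1},\ldots,2^{-n}\},\quad LW=1/N,\quad x_0\in L\Z,\quad y_0\in W\Z,\quad a\in\tfrac WL\Z.
\]
For each $L$ there are at most $1/L$, $1/W$ and $2/W$ choices of $x_0$, $y_0$ and $a$, respectively. Hence $\#\cP\le2nN^2\le N^3$.

For $\xi\in\R^3$ with $\xi_3>0$, write $\pi(\xi)=(\xi_1/\xi_3,\,\xi_2/\xi_3)$. For $P\in\cP$ define $g_P\in\SL_3(\R)$ by
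\[
g_P\xi\df N^{-1/3}\Big(\frac{\xi_1-x_0\xi_3}{L},\ \frac{\xi_2-y_0\xi_3-a(\xi_1-x_0\xi_3)}{W},\ \xi_3\Big).
\]
If $g_P\xi=(u,v,w)$ with $w>0$, then for every $j\in\Z$
\begin{equation}\label{eq:dictionary}
\pi(\xi)+(0,jW)\in P\iff|u/w|\le1\ \text{ and }\ |v/w+j|\le1.
\end{equation}
Also, for every unit square $Q\subseteq\R^2$ and every $R>0$,
\begin{equation}\label{eq:cone}
\operatorname{vol}\big\{\xi\;\big|\;0<\xi_3\le RN^{1/3},\ \pi(\xi)\in Q\big\}=R^3N/3.
\end{equation}

We call a unimodular lattice $\Lambda$ \emph{regular} if, for every $P\in\cP$:
\begin{itemize}
\item[(i)] $\lambda_1(g_P\Lambda)\ge N^{-2}$;
\item[(ii)] every non-zero vector $\nu$ in the dual of $g_P\Lambda$ with $\norm\nu\le1$ satisfies $|\nu_2|\ge N^{-4}$.
\end{itemize}
By Siegel's theorem and a union bound over $\cP$, a random lattice is regular with probability $1-O(1/N)$.

\subsection{Two ways to pierce a parallelogram}

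\begin{lem}\label{lem:test}
Every convex set $K\subseteq[0,1]^2$ of area at least $500/N$ contains a member of $\cP$.
\end{lem}

\begin{proof}
By John's theorem, the interior of $K$ contains a closed ellipse of area $120/N$. An ellipse contains a parallelogram with two vertical sides and $2/\pi$ times its area. So $K$ contains a set
\[
P'=\{|x-x'|\le L',\ |y-y'-a'(x-x')|\le W'\}\quad\text{with}\quad L'W'\ge16/N.
\]
Take a power of two $L\in(L'/4,L'/2]$. Then $W=1/(NL)\le W'/4$. Choose $x_0\in L\Z$ within $L$ of $x'$, then $y_0\in W\Z$ within $W$ of $y'+a'(x_0-x')$, and $a\in\frac WL\Z$ within $W/L$ of $a'$. On the resulting parallelogram we have $|x-x'|\le2L$ and $|y-y'-a'(x-x')|\le3W$, so it lies in $P'$.
\end{proof}

\begin{lem}\label{lem:base}
Let $\Lambda$ be a random lattice. There is a random set $Y_1(\Lambda)\subseteq[0,1]^2$ of expected size $O(N\log n)$ which, with probability at least $1-n^{-3}$, meets every $P\in\cP$ that satisfies
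\[
\lambda_1(g_P\Lambda)\ge n^{-5}.
\]
\end{lem}

\begin{proof}
Set $R=n^{11}$ and $q=n^{16}$. Given $\Lambda$, select each class of $\Lambda/q\Lambda$ independently with probability $\varrho=C_3R^{-3}\log n$, where $C_3$ is a large constant. Let $Y_1(\Lambda)$ consist of the points $\pi(\xi)\in[0,1]^2$ for which $\xi$ lies in a selected class and $0<\xi_3\le2RN^{1/3}$. By Siegel's theorem and \eqref{eq:cone}, its expected size is $O(\varrho R^3N)=O(N\log n)$.

Suppose that $\lambda_1(g_P\Lambda)\ge n^{-5}$. Hermite's basis of $g_P\Lambda$ then satisfies $n^{-5}\le\norm{b_i}\le C_0n^{10}$. In particular some $z_0\in g_P\Lambda$ is within $R/4$ of the point $(0,0,3R/2)$. Put $J_i=\lfloor R/(12\norm{b_i})\rfloor$. Then $1\le J_i\le q$ and $J_1J_2J_3\ge cR^3$, where $c=24^{-3}/C_0$. The points
\[
z_0+j_1b_1+j_2b_2+j_3b_3\qquad(j_i\in\Z,\ 0\le j_i<J_i)
\]
are within $R/2$ of $(0,0,3R/2)$, so they satisfy $|u|,|v|\le w$ and $R\le w\le2R$. Their preimages under $g_P$ lie in pairwise different classes of $\Lambda/q\Lambda$. By \eqref{eq:dictionary}, if one of these classes is selected then $Y_1(\Lambda)$ meets $P$.

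This set of classes is determined by $J_1,J_2,J_3$ and by the classes of the preimages of $z_0,b_1,b_2,b_3$. Hence at most $q^{15}$ different sets arise as $P$ varies. The probability that one of them contains no selected class is at most $q^{15}\exp(-cC_3\log n)\le n^{-3}$.
\end{proof}

The next set is much smaller. It exploits the fact that two short vectors span a plane with unusually many lattice points.

\begin{lem}\label{lem:repair}
Let $\Lambda$ be a random lattice. There is a random set $Y_2(\Lambda)\subseteq[0,1]^2$ of expected size $O(N/n^3)$ which, with probability at least $1-n^{-3}$, meets every $P\in\cP$ that satisfies
\begin{equation}\label{eq:flat}
\lambda_1(g_P\Lambda)\,\lambda_2(g_P\Lambda)^2\le n^{-9}.
\end{equation}
\end{lem}

\begin{proof}
Consider the $O(n^3)$ triples $(W,\omega,S)$ of powers of two with
\[
N^{-1}\le W\le1,\qquad N^{-2}\le\omega\le20N,\qquad1\le S\le2N^4.
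\]
A \emph{candidate} for such a triple is a pair $(\xi,j)\in\Lambda\times\Z$ with
\[
0<\xi_3\le2\omega N^{1/3},\qquad|j|\le2S,\qquad\pi(\xi)+(0,jW)\in[0,1]^2.
\]
Select the candidates independently, each with probability
\[
\varrho=\min\big\{1,\ n^{-6}S^{-1}\omega^{-3}\big\}.
\]
Let $Y_2(\Lambda)$ consist of the points $\pi(\xi)+(0,jW)$, over all triples and all selected candidates. By Siegel's theorem and \eqref{eq:cone}, each triple contributes $O(\varrho S\omega^3N)=O(N/n^6)$ points in expectation. This gives the bound on the size.

Now fix a regular $\Lambda$, and a parallelogram $P$ that satisfies \eqref{eq:flat}. Let $z_1,z_2\in g_P\Lambda$ be independent vectors of lengths $\lambda_1,\lambda_2$. By (i) and \eqref{eq:flat} we have $N^{-2}\le\lambda_2\le N$. The cross product $\nu=z_1\times z_2$ is a non-zero vector of the dual lattice, and
\[
\norm\nu\le\lambda_1\lambda_2\le(\lambda_1\lambda_2^2)^{2/3}\le1.
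\]
By (ii), $|\nu_2|\ge N^{-4}$. So one of our triples has the same $W$ as $P$ and satisfies
\[
10\lambda_2\le\omega\le20\lambda_2,\qquad\frac{\norm\nu}{|\nu_2|}\le S\le\frac{2\norm\nu}{|\nu_2|}.
\]

The map $(u,v,w)\mapsto(u,w)$ sends $\Z z_1+\Z z_2$ bijectively onto a planar lattice of covolume $|\nu_2|$. This lattice has a fundamental parallelogram of diameter at most $2\lambda_2\le\omega/5$. Therefore the number of points $(u,v,w)\in\Z z_1+\Z z_2$ with $|u|\le\omega/2$ and $\omega\le w\le2\omega$ is at least
\begin{equation}\label{eq:many}
\frac{(3\omega/5)^2}{|\nu_2|}\ge\frac{S\omega^2}{6\norm\nu}.
\end{equation}
Each of these points is orthogonal to $\nu$, so $|v|\le S\sqrt{u^2+w^2}\le2Sw$. Let $j$ be an integer nearest to $-v/w$, and let $\xi=g_P^{-1}(u,v,w)$. By \eqref{eq:dictionary}, $(\xi,j)$ is a candidate whose point lies in $P$.

If $\varrho=1$, it follows that $Y_2(\Lambda)$ meets $P$. Otherwise the product of $\varrho$ and the right-hand side of \eqref{eq:many} is
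\[
\frac{n^{-6}}{6\omega\norm\nu}\ge\frac{n^{-6}}{120\lambda_1\lambda_2^2}\ge\frac{n^3}{120},
\]
so $P$ is missed with probability at most $e^{-n^3/120}$. Altogether the probability of failure is at most $O(1/N)+N^3e^{-n^3/120}\le n^{-3}$.
\end{proof}

\subsection{Schemes of sublattices}
This subsection is purely arithmetic. A \emph{sublattice} is a subgroup $M\subseteq\Z^3$ of finite index, and the index is denoted by $[M]$. Let $\cL$ be the set of lines spanned by non-zero integer vectors, and let $\xi_\ell$ be a primitive integer vector on $\ell\in\cL$. Let $k_M(\ell)$ be the least positive integer $k$ with $k\xi_\ell\in M$, and set
\[
\delta_M(\ell)\df\tfrac13\log[M]-\log k_M(\ell).
\]
By the Chinese remainder theorem,
\begin{equation}\label{eq:additive}
\delta_{M\cap M'}=\delta_M+\delta_{M'}\qquad\text{if $[M]$ and $[M']$ are coprime}.
\end{equation}
For a prime $p$, an index $i\in\{1,2,3\}$ and an integer $m\ge1$, put
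\[
H_p^i\df\{\xi\in\Z^3\mid\xi_i\in p\Z\},\qquad E_m\df\Z\times m\Z\times m\Z.
\]
Writing $\theta=\frac13\log p$, we have
\begin{equation}\label{eq:local}
\delta_{H_p^i}(\ell)=\begin{cases}\theta&\text{if }\xi_\ell\in H_p^i,\\-2\theta&\text{otherwise,}\end{cases}
\qquad
\delta_{E_p}(\ell)=\begin{cases}2\theta&\text{if }\xi_\ell\in E_p,\\-\theta&\text{otherwise.}\end{cases}
\end{equation}
For general $m$ and every $\ell$,
\begin{equation}\label{eq:Em}
\delta_{E_m}(\ell)\ge-\tfrac13\log m,\qquad\text{and}\qquad\delta_{E_m}(\ell)=\tfrac23\log m\ \text{ if }\xi_\ell\in E_m.
\end{equation}

Set $h=2\log n$. For an arbitrary function $D\colon\cL\to\R$ write $D_M=D+\delta_M$. In the application, $D_M(\ell)$ will measure logarithmically how short the first vector of $M$ on $\ell$ is, once $M$ is rescaled to be unimodular. We say that:
\begin{itemize}
\item $M$ is \emph{deep} for $D$ if $D_M(\ell)\ge h$ for some $\ell\in\cL$;
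\item $M$ is \emph{flat} for $D$ if there are distinct lines $\ell,\ell'\in\cL$ with
\[
D_M(\ell)+2D_M(\ell')\ge0\qquad\text{and}\qquad2D_M(\ell)+D_M(\ell')\ge0.
\]
\end{itemize}

\begin{definition}\label{def:scheme}
A \emph{scheme} is a triple $(\cB,\cA,\cF)$, where $\cB$ and $\cA$ are finite sets of sublattices and $\cF$ is a finite set of positive integers.
\begin{itemize}
\item Its \emph{primes} are those that divide a member of $\cF$ or the index of a member of $\cB\cup\cA$.
\item It has \emph{size $k$} if $\#\cB\le k$, $\#\cF\le k$ and $\#\cA\le k^2$.
\item A function $D$ is \emph{admissible} if every member of $\cB$ is deep for $D$ and no member of $\cA$ is flat for $D$.
\item The scheme has \emph{type $(s,t)$} if every admissible $D$ has a \emph{witness}, that is, a pair $(\ell,m)\in\cL\times\cF$ with
\[
\xi_\ell\in E_m,\qquad D(\ell)\ge s,\qquad D(\ell)+\tfrac12\log m\ge t.
\]
\end{itemize}
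\end{definition}

A scheme of type $(s,t)$ also has every smaller type. The \emph{trivial scheme} $(\{\Z^3\},\varnothing,\{1\})$ has size $1$, type $(h,h)$, and no primes. The parameter $t$ records that a congruence condition on a line is partly as useful as shortness.

To \emph{place} a scheme at a sublattice $M$, whose index is coprime to the primes of the scheme, means to intersect all members of $\cB$ and $\cA$ with $M$. By \eqref{eq:additive}, $D$ is admissible for the placed scheme exactly when $D_M$ is admissible for the original one.

\begin{lem}\label{lem:merge}
Let $\Sigma=(\cB,\cA,\cF)$ and $\Sigma'=(\cB',\cA',\cF')$ be schemes of types $(s,t)$ and $(s',t')$ with no common prime. Let $p$ be a prime that belongs to neither, such that $\theta=\frac13\log p$ satisfies
\begin{equation}\label{eq:reach}
\theta\le\min\{s/2+t',\ 2t+s'\}.
\end{equation}
Let $M,M'$ be sublattices whose indices are powers of $p$, with $\delta_M\ge\delta_{M'}-\theta$. Let $(\ell,m)$ be a witness of $D_M$ for $\Sigma$, and let $(\ell',m')$ be a witness of $D_{M'}$ for $\Sigma'$. If $M\cap E_{mm'}$ is not flat for $D$, then $\ell=\ell'$.
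\end{lem}

\begin{proof}
Put $A=M\cap E_{mm'}=M\cap E_m\cap E_{m'}$, and write $\alpha=\frac13\log m$ and $\alpha'=\frac13\log m'$. By \eqref{eq:additive} and \eqref{eq:Em},
\begin{align*}
D_A(\ell)&\ge D_M(\ell)+2\alpha-\alpha',\\
D_A(\ell')&\ge D_{M'}(\ell')-\theta-\alpha+2\alpha'.
\end{align*}
Therefore
\begin{align*}
D_A(\ell)+2D_A(\ell')&\ge D_M(\ell)+2\big(D_{M'}(\ell')+\tfrac32\alpha'\big)-2\theta\ge s+2t'-2\theta,\\
2D_A(\ell)+D_A(\ell')&\ge2\big(D_M(\ell)+\tfrac32\alpha\big)+D_{M'}(\ell')-\theta\ge2t+s'-\theta.
\end{align*}
Both quantities are non-negative by \eqref{eq:reach}. If $\ell\ne\ell'$, then $A$ would be flat.
\end{proof}

\begin{lem}\label{lem:combine}
Let $\Sigma$ be a scheme of type $(s,t)$, and let $p$ be a prime such that $\theta=\frac13\log p$ satisfies \eqref{eq:reach}.
\begin{itemize}
\item[(A)] From $\Sigma$ and three schemes $\Sigma_1,\Sigma_2,\Sigma_3$ of type $(s',t')$ one can form a scheme of type
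\[
(s'+2\theta,\ t'+2\theta).
\]
\item[(B)] From $\Sigma$ and one scheme $\Sigma_1$ of type $(s',t')$ one can form a scheme of type
\[
\big(\min\{s',\,s+\theta\},\ \min\{t'+\tfrac32\theta,\,t+\theta\}\big).
\]
\end{itemize}
In both cases we assume that the sets of primes of the given schemes are pairwise disjoint and do not contain $p$. The size of the new scheme is the sum of the given sizes, and its only additional prime is $p$.
\end{lem}

\begin{proof}
Denote the third components of $\Sigma$ and $\Sigma_i$ by $\cF$ and $\cF_i$.

(A) Place $\Sigma$ at $\Z^3$ and $\Sigma_i$ at $H_p^i$. Take the union of the first components and the union of the second components, and add to the latter the sublattices $E_{mm'}$ with $m\in\cF$ and $m'\in\cF_1\cup\cF_2\cup\cF_3$. Let the third component be $\cF_1\cup\cF_2\cup\cF_3$.

Let $D$ be admissible. Then $D$ has a witness $(\ell,m)$ for $\Sigma$, and $D_{H_p^i}$ has a witness $(\ell_i,m_i)$ for $\Sigma_i$. By \eqref{eq:local}, Lemma \ref{lem:merge} applies with $M=\Z^3$ and $M'=H_p^i$. Hence $\ell_1=\ell_2=\ell_3=\ell$. Since $\xi_\ell$ is primitive, it lies outside $H_p^i$ for some $i$. For this $i$ we have $D(\ell)=D_{H_p^i}(\ell)+2\theta$, so $(\ell,m_i)$ is a witness of the required type.

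(B) Place $\Sigma$ at $E_p$ and $\Sigma_1$ at $\Z^3$. Take unions as before, and add to the second component the sublattices $E_p\cap E_{mm'}$ with $m\in\cF$ and $m'\in\cF_1$. Let the third component be $\cF\cup p\cF_1$.

Let $D$ be admissible. Then $D_{E_p}$ has a witness $(\ell,m)$ for $\Sigma$, and $D$ has a witness $(\ell_1,m_1)$ for $\Sigma_1$. By \eqref{eq:local}, Lemma \ref{lem:merge} applies with $M=E_p$ and $M'=\Z^3$, so $\ell_1=\ell$. If $\xi_\ell\in E_p$, then $(\ell,pm_1)$ is a witness of type $(s',t'+\frac32\theta)$. Otherwise $D(\ell)=D_{E_p}(\ell)+\theta$, and $(\ell,m)$ is a witness of type $(s+\theta,t+\theta)$.

Finally, let $k$ and $k_i$ be the sizes of $\Sigma$ and $\Sigma_i$. In both cases the first and third components have at most $k+\sum k_i$ members. The second has at most $k^2+\sum k_i^2+k\sum k_i\le(k+\sum k_i)^2$ members.
\end{proof}

Using the two constructions together makes the type grow faster than the size.

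\begin{lem}\label{lem:scheme}
There is $\gamma\in(0,0.92)$ such that, for all large $n$, there exists a scheme of type $(5n,7n)$ and size at most $7.35\,n^\gamma$.
\end{lem}

\begin{proof}
We have
\[
11.5^{0.92}<9.46,\quad5.59^{0.92}>4.87,\quad4^{0.92}<3.59,\quad13.49^{0.92}>10.95.
\]
Consequently the strict inequalities
\begin{equation}\label{eq:numerics}
7.35+3\cdot11.5^\gamma<7.35\cdot5.59^\gamma,\qquad7.35+4^\gamma<13.49^\gamma
\end{equation}
hold for $\gamma=0.92$. By continuity they hold for some $\gamma\in(0,0.92)$, which we fix.

We build a rooted tree whose vertices are labeled by types of the two forms
\[
X(\tau)=(5\tau,7\tau),\qquad Z(\tau)=(0,\tau).
\]
The root is $X(n)$. A vertex is a leaf if the second entry of its label is at most $h$. Every other vertex has children, and a number $\theta_0$, according to the following table.
\[
\begin{array}{c|c|c}
\text{vertex}&\text{children}&\theta_0\\ \hline
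X(5.59\tau)&X(\tau)\text{ and three copies of }Z(11.5\tau)&14\tau\\
Z(13.49\tau)&X(\tau)\text{ and }Z(4\tau)&6.5\tau
\end{array}
\]
The second entry decreases by a factor of at least $1.9$ from a vertex to a child, so the tree is finite. In the first row $\tau>h/40$, and in the second row $\tau>h/14$. In both rows, therefore, $\theta_0\ge h/3$, and $\tau\ge100$ when $n$ is large.

Give $X(\tau)$ the weight $7.35\,\tau^\gamma$ and $Z(\tau)$ the weight $\tau^\gamma$. By \eqref{eq:numerics}, the weight of a vertex exceeds the total weight of its children. Every leaf has weight at least $1$. Hence there are at most $7.35\,n^\gamma$ leaves, and fewer than $n$ inner vertices.

Since $e^{3\theta_0}\ge e^h=n^2$, the prime number theorem shows that the interval $[\frac12e^{3\theta_0},e^{3\theta_0}]$ contains more than $n$ primes. So we can assign distinct primes $p$ to the inner vertices in such a way that $\theta=\frac13\log p$ lies in $[\theta_0-1,\theta_0]$.

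Put the trivial scheme at every leaf, and work towards the root. At an inner vertex apply Lemma \ref{lem:combine}, with $\Sigma$ the scheme of the child $X(\tau)$. In both rows $\theta_0$ equals the right-hand side of \eqref{eq:reach}, because
\[
\min\{2.5\tau+11.5\tau,\ 14\tau\}=14\tau,\qquad\min\{2.5\tau+4\tau,\ 14\tau\}=6.5\tau.
\]
In the first row, part (A) gives the type $(28\tau-2,\,39.5\tau-2)$, which is at least $X(5.59\tau)=(27.95\tau,\,39.13\tau)$. In the second row, part (B) gives the type
\[
\big(0,\ \min\{13.75\tau-1.5,\ 13.5\tau-1\}\big),
\]
which is at least $Z(13.49\tau)$. Thus every vertex receives a scheme of the type given by its label. The size of the scheme at the root is the number of leaves.
\end{proof}

\subsection{Proof of Theorem \ref{thm:net}}
Let $(\cB,\cA,\cF)$ be the scheme of Lemma \ref{lem:scheme}, and let $k\le7.35\,n^\gamma\le n$ be its size. Let $\Gamma$ be the subgroup of $\SL_3(\Z)$ that preserves every member of $\cB\cup\cA$. It has finite index. Choose $g\Gamma$ according to the invariant probability measure on $\SL_3(\R)/\Gamma$, and set
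\[
\Lambda_M\df[M]^{-1/3}gM\qquad\big(M\in\cB\cup\cA\cup\{\Z^3\}\big).
\]
Each $\Lambda_M$ is unimodular and has an $\SL_3(\R)$-invariant law, so it is a random lattice. These lattices are not independent, but we use only expectations and union bounds. Define
\[
Y\df\bigcup_{M\in\cB}Y_1(\Lambda_M)\ \cup\bigcup_{M\in\cA}Y_2(\Lambda_M).
\]
The expected size of $Y$ is
\[
O(kN\log n+k^2N/n^3)=O(Nn^\gamma\log n).
\]
With probability at least $1-(k+k^2)n^{-3}-O(1/N)$, the lattice $\Lambda_{\Z^3}$ is regular and the conclusions of Lemmas \ref{lem:base} and \ref{lem:repair} hold for all the sets in the union. By Markov's inequality we can fix an outcome with these properties and with $\#Y=O(Nn^\gamma\log n)$. We also fix a representative $g$.

Suppose that some $P\in\cP$ is disjoint from $Y$. Define
\[
D(\ell)\df-\log\norm{g_Pg\,\xi_\ell}-3\log n\qquad(\ell\in\cL).
\]
The shortest non-zero vector of $g_P\Lambda_M$ on the line $g_Pg\ell$ has length
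\begin{equation}\label{eq:length}
[M]^{-1/3}\,k_M(\ell)\norm{g_Pg\,\xi_\ell}=n^{-3}e^{-D_M(\ell)}.
\end{equation}

Let $M\in\cB$. Since $Y_1(\Lambda_M)$ misses $P$, Lemma \ref{lem:base} gives $\lambda_1(g_P\Lambda_M)<n^{-5}$. By \eqref{eq:length}, $M$ is deep for $D$.

Let $M\in\cA$. If $M$ were flat for $D$, then by \eqref{eq:length} the lattice $g_P\Lambda_M$ would contain independent vectors of lengths $r\le r'$ with $r(r')^2\le n^{-9}$. Then \eqref{eq:flat} would hold, and $Y_2(\Lambda_M)$ would meet $P$. So $M$ is not flat.

Thus $D$ is admissible, and there is a line $\ell$ with $D(\ell)\ge5n$. This gives $\lambda_1(g_P\Lambda_{\Z^3})\le e^{-5n}<N^{-2}$, which contradicts the regularity of $\Lambda_{\Z^3}$.

We conclude that $Y$ meets every member of $\cP$. By Lemma \ref{lem:test}, it is a $(500/N)$-net. Fix $\beta\in(\gamma,0.92)$. For small $\eps$, take the least $n$ with $500/2^n\le\eps$. Then
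\[
\#Y=O(Nn^\gamma\log n)=O\big(\eps^{-1}\log^\beta(1/\eps)\big).
\]
The remaining values of $\eps\in(0,1/2]$ are covered by increasing the constant. \qed

\section{Some Open Problems}\label{sec:open}

\subsection{The true order of growth}
The number $0.92$ enters only through Lemma \ref{lem:scheme}, so a more economical scheme would improve all three theorems.

\begin{question}
Is there $c>0$ such that every $\eps$-net in the unit square has at least $c\,\eps^{-1}\log^c(1/\eps)$ points? A positive answer would rule out Danzer sets of finite density.
\end{question}

\subsection{Higher dimensions}
In Lemma \ref{lem:repair}, a point is moved into $P$ along a single vertical direction, at a cost of $O(S)$ candidates, and this cost is repaid by the factor $S$ in \eqref{eq:many}. For thin tubes in $\R^d$ the corresponding cost is of order $S^{d-1}$, and the argument breaks down.

\begin{question}
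Let $d\ge3$. Is there a dense forest of finite density in $\R^d$ with $T(\eps)=o\big(\eps^{-(d-1)}\log(1/\eps)\big)$?
\end{question}

\subsection{Separated obstacles}
Boshernitzan and Conway asked whether a Danzer set can be uniformly separated (see \cite{Adiceam}). Our construction gives no lower bound on the distance between two obstacles.

\begin{question}
Can the set in Theorem \ref{thm:forest} be chosen uniformly separated?
\end{question}

\end{document}
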